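\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sX}{\mathcal X}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\ab}{{\rm ab}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The maximal abelian extension of $\C((x,y))$ is quasi-algebraically closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Artin's conjecture on $\mathbb Q^{\ab}$ for the fraction field of an excellent strictly henselian local domain of dimension two and residue characteristic zero: its maximal abelian extension is $C_1$. More precisely, every rationally connected variety over such a field has a point in a cyclic extension. This strengthens a theorem of Colliot-Th\'el\`ene--Ojanguren--Parimala \cite{COP02}.
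\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an excellent henselian local domain of dimension two with algebraically closed residue field $k$. Let $K$ be its fraction field and $K^\ab$ the maximal abelian extension of $K$. The basic examples are $R=\C[[x,y]]$ and the local ring of an irreducible germ of complex analytic surface.

Recall that a field is \emph{quasi-algebraically closed}, or $C_1$, if every form of degree $d\ge1$ in more than $d$ variables over it has a nontrivial zero. Rational connectedness and separable rational connectedness are always meant geometrically. They coincide for smooth projective varieties in characteristic zero. Our main result is the following.

\begin{thm}\label{thm.main}
Assume that $k$ has characteristic zero.
\begin{itemize}
\item[1)] Every smooth projective rationally connected variety over $K$ has a point in a cyclic extension $K(x^{1/e})$, for some $x\in R$ and $e\ge1$.
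\item[2)] Every smooth projective rationally connected variety over $K^\ab$ has a rational point.
\item[3)] The field $K^\ab$ is $C_1$. More generally, forms of positive degrees $d_1,\dots,d_r$ in more than $d_1+\dots+d_r$ variables over $K^\ab$ have a nontrivial common zero.
\end{itemize}
\end{thm}

The model for this statement is the field $\mathbb Q^\ab$. It has cohomological dimension one by class field theory. Shafarevich conjectured that its absolute Galois group is free, and Artin conjectured that it is $C_1$; see \cite{Lan52}, \cite{Wit10} for the latter. For $K^\ab$, the bound on the cohomological dimension is due to Colliot-Th\'el\`ene--Ojanguren--Parimala \cite{COP02}. The analogue of Shafarevich's conjecture for $K=k((x,y))$ is due to Harbater \cite{Har09}. Theorem~\ref{thm.main} supplies the analogue of Artin's conjecture. It is not a formal consequence of the cohomological statement, since fields of cohomological dimension one need not be $C_1$ \cite{Ax65}. Recent progress on the $C_1$ property concerns other fields, namely tame valued fields \cite{GK26} and function fields of real curves \cite{Wu26}.

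Part 1) is deduced from a result which holds in any characteristic. By a finite extension of a complete discrete valuation ring we mean its integral closure in a finite extension of its fraction field.

\begin{thm}\label{thm.disc}
Let $O$ be a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field. Let $X$ be a smooth projective scheme with separably rationally connected fibres over the localization $O[[y]]_{(\pi)}$. Then $X$ has a point over $\Frac(O'[[y]])$ for some finite extension $O'$ of $O$.
\end{thm}

If the equations of $X$ are polynomial in $y$, this is the theorem of Graber--Harris--Starr \cite{GHS03} and de~Jong--Starr \cite{dJS03}. A diagonal equation of degree invertible in $O$ can be made polynomial by Weierstrass preparation, an argument used in \cite{CDLR82}. In general the moduli of $X$ are transcendental, and we can only approximate $X$ by a variety $X'$ whose coefficients are algebraic functions of $y$. Hensel's lemma does not carry a point of $X'$ over to $X$. The precision which it requires depends on the indeterminacy of that point at the origin, and the point is found only after $X'$ has been chosen.

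The heart of the paper is Theorem~\ref{thm.pert}, according to which the precision can be fixed in advance. The obstruction to moving the point lies in a group $H^1$ on a blow-up of $\Spec O[[y]]$. We cancel it by attaching rational curves with prescribed tangent directions, in the manner of the combs of \cite{KMM92} and \cite{GHS03}. These curves are taken from a bounded family, constructed in Section~\ref{sec.curves}, so that all losses of precision are independent of the blow-up. The gluing, in Sections~\ref{sec.polar} and~\ref{sec.proof}, combines Elkik's version of Newton's method \cite{Elk73} with a covering of the kind used in formal patching \cite{HH10}. Theorems~\ref{thm.main} and~\ref{thm.disc} are proved in Section~\ref{sec.app}, together with the following consequence.

\begin{cor}\label{cor.solv}
Let $k$ be algebraically closed of any characteristic. Every smooth projective separably rationally connected variety over $k((x,y))$ has a point in a finite normal extension with solvable automorphism group.
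\end{cor}

The last section lists some questions which our method leaves open.

\section{The perturbation theorem}\label{sec.pert}

The following data are fixed until the end of Section~\ref{sec.proof}. Let $O$ be a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field $k$. Let $\bar O$ be its integral closure in an algebraic closure of $\Frac O$. Let $\Delta$ be a nonzero element of the ideal $(\pi,y)\subset O[y]$, and let $B$ be a finitely generated $O[y]$-algebra. Let $\sX\subset\PP^N_B$ be a closed subscheme, given by fixed homogeneous equations, such that
\[
\sX[1/\Delta]\longrightarrow \Spec B[1/\Delta]
\]
is smooth with separably rationally connected fibres.

Let $O'$ be a finite extension of $O$ and $t\colon B\to O'[[y]]$ a homomorphism of $O[y]$-algebras. We write $X_t$ for the variety over $\Frac(O'[[y]])$ obtained from $\sX$ by base change along $t$.

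\begin{thm}[Perturbation]\label{thm.pert}
There is an integer $m\ge1$ with the following property. Let $O'$ be any finite extension of $O$, and let $t,t'\colon B\to O'[[y]]$ be homomorphisms of $O[y]$-algebras which are congruent modulo $\Delta^m$. If $X_{t'}$ has a rational point, then $X_t$ has a point over $\Frac(O''[[y]])$ for some finite extension $O''$ of $O'$.
\end{thm}

We denote by $\sX_i=\Spec B_i\subset\mathbb A^N_B$, for $0\le i\le N$, the standard affine charts of $\sX$, and by
\[
T_i=\Spec\,\mathrm{Sym}(\Omega_{B_i/B})
\]
their tangent schemes. A point of $T_i$ with values in a ring $A$ is a point $w\in\sX_i(A)$ together with a vector of $A^N$ killed by the Jacobian matrix of $\sX_i$ at $w$. We call such a vector a \emph{tangent vector} at $w$.

\section{Hensel's lemma with bounded loss}\label{sec.hensel}

The next lemma is a form of \cite[Lemme~1]{Elk73}. We include the proof, because it matters that the constant does not depend on $A$.

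\begin{lem}\label{lem.hensel}
Let $\Lambda$ be a noetherian $O[y]$-algebra. Let $Y$ be a closed subscheme of an affine or projective space over $\Lambda$, such that $Y[1/\Delta]$ is smooth over $\Lambda[1/\Delta]$. Every sufficiently large integer $c$ has the following property.

Let $A$ be a $\Delta$-adically complete $\Lambda$-algebra in which $\Delta$ is not a zero divisor. Let $h\in A$ and $n>2c$. Then every point of $Y(A/h\Delta^n)$ is congruent modulo $h\Delta^{n-c}$ to a point of $Y(A)$.
\end{lem}

\begin{proof}
It suffices to find one such $c$. Assume first that $Y$ is affine, defined by an ideal $I$ of a polynomial ring $\Lambda[Z]$. Let $f$ be a column vector of generators of $I$ and $J$ its Jacobian matrix. The map $I/I^2\to\Omega_{\Lambda[Z]/\Lambda}\otimes\sO(Y)$ has a retraction after inverting $\Delta$. Clearing denominators, we find an integer $c$ and a matrix $G$ over $\Lambda[Z]$ with
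\[
\Delta^cf\equiv JGf \pmod{I^2}.
\]
Let $a$ be a vector with entries in $A$ such that $f(a)=h\Delta^nu$, and put $\epsilon=h\Delta^{n-c}G(a)u$. Evaluating the congruence at $a$ and dividing by $\Delta^c$ gives
\[
f(a)\equiv J(a)\epsilon \pmod{h^2\Delta^{2n-c}}.
\]
By Taylor's formula, $f(a-\epsilon)\equiv0$ modulo $h\Delta^{2n-2c}$. As $2n-2c>n$, we can repeat this step. The sum of the corrections converges and is divisible by $h\Delta^{n-c}$.

If $Y\subset\PP^N_\Lambda$, let $Y'$ be the scheme of idempotent matrices of size $N+1$ and rank one whose image is a point of $Y$. It is affine, and it is a torsor under a vector bundle over $Y$. So every point of $Y(A/h\Delta^n)$ lifts to $Y'$, and we apply the affine case to $Y'$.
\end{proof}

\section{A bounded family of rational curves}\label{sec.curves}

\subsection{Tangent directions}

A morphism $f\colon\PP^1\to Y$ to a smooth variety is \emph{very free} if $f^*T_Y$ is ample, that is, if $H^1(\PP^1,f^*T_Y(-2))=0$. This group contains the obstructions to deforming $f$ with prescribed $1$-jet at $0$. Hence the map $f\mapsto(f(0),f'(0))$, from the scheme of very free morphisms to the tangent bundle of $Y$, is smooth. The same holds in smooth projective families; see \cite[II.1]{Kol96}.

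\begin{lem}\label{lem.jet}
Let $Y$ be a smooth projective separably rationally connected variety over an algebraically closed field. Every tangent vector $u$ at a point $w\in Y$ is of the form $f'(0)$, with $f$ very free and $f(0)=w$.
\end{lem}

\begin{proof}
There is a very free curve through every point of such a variety \cite[IV.3.9]{Kol96}. For $u=0$, compose such a curve with $\tau\mapsto\tau^2$.

For $u\neq0$, let $\tilde Y$ be the blow-up of $Y$ at $w$, which is again separably rationally connected. Consider the very free curves $g$ on $\tilde Y$ for which $g(0)$ is the point $[u]$ of the exceptional divisor. Their derivatives $g'(0)$ fill a nonempty open subset of the tangent space. So one of them is transversal to the exceptional divisor at $0$. Let $f$ be its composite with $\tilde Y\to Y$. Then $f'(0)$ is a nonzero multiple of $u$. The bundle $f^*T_Y$ is ample, since it contains $g^*T_{\tilde Y}$ as a subsheaf of full rank. It remains to rescale the parameter.
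\end{proof}

\subsection{Families of curves}

A \emph{family of curves} on the chart $\sX_i$ is a pair $(C,\zeta)$ of the following kind.
\begin{itemize}
\item $C$ is a finitely generated $B_i$-algebra such that $C[1/\Delta]$ is smooth over $B_i[1/\Delta]$. We write $w\in\sX_i(C)$ for the structural point.
\item $\zeta=(\zeta_0,\dots,\zeta_N)\in C[\sigma]^{N+1}$ satisfies the homogeneous equations of $\sX$. Moreover $\zeta_i(0)=1$, and $\zeta(0)$ represents $w$.
\end{itemize}
In the affine coordinates of $\sX_i$, the curve is
\begin{equation}\label{eq.psi}
\psi(\sigma)=(\zeta_j/\zeta_i)_{j\ne i}=w+\sigma v+\sigma^2r,\qquad r\in C[\sigma,1/\zeta_i]^N,
\end{equation}
where $v\in C^N$ is a tangent vector at $w$. For a ring homomorphism $W\colon C\to A$, we write $w(W)$, $v(W)$, $\zeta(W,\sigma)$, $\psi(W,\sigma)$ for the images of these objects. The \emph{constant family} is the one with $C=B_i$ and $\zeta$ independent of $\sigma$. It has $v=0$.

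\begin{prop}\label{prop.bounded}
There are an integer $c_0\ge0$ and, on each chart $\sX_i$, a family of curves $(C_i,\zeta^{(i)})$ with the following property. Let $(\bar w,\bar u)\in T_i(\bar O)$ be a point at which $\Delta$ takes a nonzero value $\delta$. Then there is a homomorphism $W\colon C_i\to\bar O$ with $w(W)=\bar w$ and $v(W)=\delta^{c_0}\bar u$.
\end{prop}

\begin{proof}
Consider the scheme of very free morphisms from $\PP^1$ to the fibres of $\sX[1/\Delta]$ which send $0$ into $\sX_i$. It is smooth over $T_i[1/\Delta]$, and it surjects onto $T_i[1/\Delta]$ by Lemma~\ref{lem.jet}. Let $M$ be a disjoint union of finitely many of its affine open subschemes such that $M\to T_i[1/\Delta]$ is still surjective.

Choose generators $g_1,\dots,g_s$ of $\sO(M)$ over $\sO(T_i)[1/\Delta]$. For $\nu\ge0$, let $C^{(\nu)}\subset\sO(M)$ be the $\sO(T_i)$-subalgebra generated by the $\Delta^\nu g_j$. These algebras decrease with $\nu$, and $C^{(\nu)}[1/\Delta]=\sO(M)$. We claim that for some $\nu$, every point of $T_i(\bar O)$ at which $\Delta\neq0$ lifts to $\Spec C^{(\nu)}$.

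Otherwise, choose for each $\nu$ such a point $q_\nu$ which does not lift. Let $V^*$ be a nonprincipal ultrapower of $\bar O$ indexed by the integers $\nu$. It is a valuation ring with algebraically closed fraction field. The $q_\nu$ define a point $q\in T_i(V^*)$, at which $\Delta$ takes a nonzero value $\delta^*$. The ring $V=V^*[1/\delta^*]$ is again a valuation ring with algebraically closed fraction field, hence it is strictly henselian. As $M\to T_i[1/\Delta]$ is smooth and surjective, $q$ lifts to $M(V)$.

The values of the $g_j$ at this lift lie in $(\delta^*)^{-\nu_0}V^*$ for some integer $\nu_0$. So $q$ extends to a homomorphism $C^{(\nu_0)}\to V^*$. Since $C^{(\nu_0)}$ is finitely presented over $\sO(T_i)$, the point $q_\nu$ extends to $C^{(\nu_0)}$ for infinitely many $\nu$. For $\nu\ge\nu_0$ it then extends to the subalgebra $C^{(\nu)}$. This contradiction proves the claim. Let $C_i$ be an algebra $C^{(\nu)}$ as in the claim.

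Let $\tau$ be the coordinate on $\mathbb A^1\subset\PP^1$. The closed subset of $\mathbb A^1\times M$ which the universal morphism sends outside $\sX_i$ is disjoint from $\{\tau=0\}$. So it lies in the zero locus of an element of $1+\tau\sO(M)[\tau]$. Replacing this element by a power, we see that the universal morphism is represented, near $\tau=0$, by a vector in $\sO(M)[\tau]^{N+1}$ whose $i$-th entry has constant term $1$. This entry is not a zero divisor, so the vector satisfies the homogeneous equations of $\sX$. Its constant term has entries in $C_i$.

Substitute $\tau=\Delta^{c_0}\sigma$, with $c_0$ large and independent of $i$. We obtain a vector $\zeta^{(i)}\in C_i[\sigma]^{N+1}$, for which $v$ is $\Delta^{c_0}$ times the tautological tangent vector of $T_i$.
\end{proof}

\subsection{The constants}\label{ss.const}

From now on we use only the constant families and the families of Proposition~\ref{prop.bounded}. Fix an integer $c\ge1$ for which Lemma~\ref{lem.hensel} holds for $\sX$ over $B$, and for $T_i$ and $\Spec C_i$ over $B_i$, for all $i$. Put
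\begin{equation}\label{eq.const}
a=2c+1,\qquad \ell=a+c_0,\qquad b=\ell+c+1,\qquad m=\ell+b+2c.
\end{equation}
We shall prove Theorem~\ref{thm.pert} with this value of $m$.

\section{Polar parts on a model}\label{sec.polar}

The constants \eqref{eq.const} are now fixed. In this section and the next we write $O$ for the finite extension $O'$ of Theorem~\ref{thm.pert}, and we enlarge it several times. We let $\pi$ be its uniformizer, $R=O[[y]]$ and $K=\Frac R$. Assume that $X_{t'}(K)\neq\varnothing$.

A \emph{model} is an integral scheme $S$, projective and birational over $\Spec R$, together with a morphism $z^0\colon S\to\sX$ lying over $t'$. On a model we consider the coherent sheaf
\[
\sT=\mathcal Hom\big((z^0)^*\Omega_{\sX/B},\sO_S\big).
\]
Over the inverse image of $\sX_i$, it is the kernel of the Jacobian matrix acting on $\sO_S^N$. Its formation commutes with flat base change. For a closed point $p\in S$, let $A_p$ be the $\Delta$-adic completion of $\sO_{S,p}$. Then $\sT_p\otimes A_p$ is the module of tangent vectors at $z^0\in\sX(A_p)$.

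\begin{prop}\label{prop.model}
After a finite extension of $O$, there exist
\begin{itemize}
\item[(i)] a model $(S,z^0)$;
\item[(ii)] a nonempty effective Cartier divisor $D\subset S$, finite over $\Spec R$, with affine complement $U$, such that $D\cap V(\Delta)$ is the finite set $P$ of closed points of $D$, and a local equation $\lambda_p$ of $D$ at each $p\in P$;
\item[(iii)] for each $p\in P$, one of the families $(C_p,\zeta_p)$ of Section~\ref{ss.const} and a homomorphism $W_p^0\colon C_p\to A_p$ with $w(W_p^0)=z^0$,
\end{itemize}
such that the following holds. For any elements $e_p\in\sT_p[1/\lambda_p]$, $p\in P$, there are $\xi\in\sT(U)$, $\xi_p\in\sT_p\otimes A_p$ and $\theta_p\in R$ with
\begin{equation}\label{eq.linear}
\Delta^\ell e_p=\xi_p-\xi+\theta_p\,\frac{v(W_p^0)}{\lambda_p}\qquad\text{for all }p\in P.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a first model.}
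Represent a point of $X_{t'}(K)$ by a nonzero vector in $R^{N+1}$. Blow up the product of the maximal ideal of $R$ with the ideal generated by the entries of this vector, and normalize. The result is a normal model whose closed fibre has dimension one. We call the curves in the closed fibre \emph{exceptional}.

We may assume that $\pi$ is a uniformizer at the generic point of every exceptional curve. Indeed, let $O\subset V$ be an extension of discrete valuation rings whose residue field extension is finitely generated. By Epp's theorem \cite{Epp73}, after a finite extension of $O$ and normalization, $\pi$ becomes a uniformizer at all the primes above $V$. (If $k$ has characteristic zero, this is Abhyankar's lemma.) The property persists under further finite extensions of $O$, as these are given by Eisenstein polynomials. We apply this to the finitely many exceptional curves, and normalize the base change of the model. Let $S_1$ be the resulting model and $\sT_1$ its sheaf $\sT$.

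All but finitely many closed points $q$ of an exceptional curve satisfy the following conditions. We call such points \emph{good}.
\begin{itemize}
\item The ring $\sO_{S_1,q}$ has a regular system of parameters $(\pi,\mu_q)$.
\item In this ring, $\Delta$ is a unit times a power of $\pi$.
\item For a chart $\sX_i$ containing $z^0(q)$, the module $\sT_{1,q}$ is a direct summand of $\sO_{S_1,q}^N$.
\end{itemize}
For the last condition, note that $\sO_{S_1}^N/\sT_1$ is torsion free, hence locally free in codimension one.

If $q$ is good, then $\sO_{S_1,q}/\mu_q$ is a discrete valuation ring with uniformizer $\pi$ and residue field $k$. It equals $O$, since $O$ is complete. Thus $\mu_q=0$ defines a section $D_q$ of $S_1\to\Spec O$. It is a Cartier divisor whose only closed point is $q$. Let $\delta_q\in O$ be the value of $\Delta$ on $D_q$. It is nonzero, and $\Delta/\delta_q$ is a unit at $q$.

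\smallskip
\emph{Step 2: generators for $H^1$.}
We claim that $H^1(S_1,\sT_1\otimes\sL)=0$ for every line bundle $\sL$ of sufficiently large degree on each exceptional curve. The fibres of $S_1\to\Spec R$ have dimension at most one, so $H^1$ is right exact on coherent sheaves. By Nakayama's lemma it suffices to prove the vanishing on the closed fibre. There it follows by d\'evissage from the Riemann--Roch theorem on integral curves.

For $q$ good and $u\in\sT_{1,q}$, let $\partial(u/\mu_q)\in H^1(S_1,\sT_1)$ be the coboundary of the polar part of $u/\mu_q$ along $D_q$. Let $Q'$ be a finite set of good points with sufficiently many points on each exceptional curve. Apply the claim to $\sL=\sO(\sum_{q\in Q'}D_q)$. It shows that every element of $H^1(S_1,\sT_1)$ has the form $\sum_{q\in Q'}\partial(u_q/\mu_q)$.

The $R$-module $H^1(S_1,\sT_1)$ is finitely generated. We write each generator in this form, using pairwise disjoint sets $Q'$. We obtain a finite set $Q$ of good points, and a single vector $u_q\in\sT_{1,q}$ for each $q\in Q$, such that
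\begin{equation}\label{eq.gen}
\text{the classes $\partial(u_q/\mu_q)$, $q\in Q$, generate $H^1(S_1,\sT_1)$.}
\end{equation}

\smallskip
\emph{Step 3: the curves.}
For $q\in Q$, the pair $(z^0,u_q)$ modulo $\mu_q$ is a point of $T_i(O)$ at which $\Delta$ takes the value $\delta_q$. By Proposition~\ref{prop.bounded}, there is a homomorphism $\overline W_q\colon C_i\to\bar O$ such that
\[
w(\overline W_q)=z^0\bmod\mu_q,\qquad v(\overline W_q)=\delta_q^{c_0}u_q\bmod\mu_q.
\]
After a finite extension of $O$, all the $\overline W_q$ take values in $O$. This time we base change $S_1$ without normalizing. The base change is flat. So $S_1$ remains a model, the points of $Q$ remain good, and \eqref{eq.gen} remains true.

Let $\rho\colon S\to S_1$ be the blow-up of the ideals $(\mu_q,\delta_q^a)$, each of which is cosupported at the point $q\in Q$. Let $p$ be the closed point of the strict transform $\tilde D_q$ of $D_q$. A local equation of $\tilde D_q$ at $p$ is
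\[
\lambda_p=\mu_q/\delta_q^a .
\]
Put $u_p=u_q$, and denote by $P_1$ the set of these points $p$.

Regard $A_p$ as a $B_i$-algebra through $z^0$. The composite of $\overline W_q$ with $O\to A_p$ is a homomorphism of $B_i$-algebras modulo the ideal $\mu_qA_p=\lambda_p\Delta^aA_p$. Since $a>2c$, Lemma~\ref{lem.hensel} applies with $h=\lambda_p$. It gives a homomorphism $W_p^0\colon C_i\to A_p$ with $w(W_p^0)=z^0$, congruent to $\overline W_q$ modulo $\lambda_p$. We take $(C_p,\zeta_p)=(C_i,\zeta^{(i)})$.

Near the points of $Q$, the sheaf $\sT_1$ is a direct summand of $\sO^N$. Hence the sheaf $\sT$ of the model $S$ is $\rho^*\sT_1$, and it is a direct summand of $\sO^N$ at $p$. Therefore
\begin{equation}\label{eq.v}
v(W_p^0)-\Delta^{c_0}u_p\in\lambda_p(\sT_p\otimes A_p).
\end{equation}

We have blown up regular sequences, so $R\rho_*\sO_S=\sO_{S_1}$ and $H^1(S,\sT)=H^1(S_1,\sT_1)$. The function $\delta_q^a/\mu_q=1/\lambda_p$ is regular on $\rho^{-1}(q)\setminus\{p\}$. Thus, under this identification,
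\[
\Delta^a\,\partial(u_q/\mu_q)=\partial(\delta_q^au_q/\mu_q)=\partial(u_p/\lambda_p).
\]
By \eqref{eq.gen},
\begin{equation}\label{eq.gen2}
\text{the classes $\partial(u_p/\lambda_p)$, $p\in P_1$, generate $\Delta^aH^1(S,\sT)$.}
\end{equation}

\smallskip
\emph{Step 4: the divisor.}
Choose an ample effective Cartier divisor $D'$ on $S$ which avoids $P_1$ and the generic points of $V(\Delta)$. Replacing $D'$ by a multiple, we may assume that $D=D'+\sum_{q\in Q}\tilde D_q$ is ample. Then $D$ is nonempty and $U=S\setminus D$ is affine.

The scheme $V(\Delta)$ has dimension one and contains the closed fibre of $S$, and $D$ contains none of its generic points. So $D$ is finite over $\Spec R$, and $D\cap V(\Delta)$ is the set $P$ of its closed points. For $p\in P\setminus P_1$, choose any local equation $\lambda_p$ of $D$. Take the constant family on a chart containing $z^0(p)$, with $W_p^0$ given by $z^0$, and put $u_p=0$. Then \eqref{eq.v} holds for all $p\in P$.

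As $R$ is henselian, $D$ is a disjoint union of local schemes. As $U$ is affine, we get an exact sequence
\[
\sT(U)\longrightarrow\bigoplus_{p\in P}\sT_p[1/\lambda_p]\big/\sT_p\xrightarrow{\ \partial\ }H^1(S,\sT)\longrightarrow0 .
\]
Given the $e_p$, this sequence and \eqref{eq.gen2} yield $\xi'\in\sT(U)$, $\xi_p'\in\sT_p$ and $\theta_p\in R$ with
\[
\Delta^ae_p=\xi_p'-\xi'+\theta_pu_p/\lambda_p .
\]
Multiplying by $\Delta^{c_0}$ and using \eqref{eq.v}, we obtain \eqref{eq.linear}.
\end{proof}

\section{Proof of Theorem~\ref{thm.pert}}\label{sec.proof}

Take the data of Proposition~\ref{prop.model}. Let $A_U$ and $A_p'$ be the $\Delta$-adic completions of $\sO(U)$ and of $\sO_{S,p}[1/\lambda_p]$. There are natural maps
\[
A_U\longrightarrow A_p'\longleftarrow A_p .
\]
These rings are noetherian, and $\Delta$ is not a zero divisor in any of them. The ring $A_p'$ is nonzero, because $\lambda_p$ is a unit at the generic points of $V(\Delta)$ which specialize to $p$.

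We regard all these rings as $B$-algebras through $t$, so that points of $\sX$ with values in them lie over $t$. Since $t\equiv t'$ modulo $\Delta^m$, the morphism $z^0$ defines such points modulo $\Delta^m$.

\subsection{Approximate solutions}

A \emph{solution of level $n$} consists of a point $z\in\sX(A_U)$ and, for each $p\in P$, a homomorphism of $B$-algebras $W_p\colon C_p\to A_p$ and an element $\eta_p\in A_p$, such that
\begin{gather}
z\equiv z^0,\qquad W_p\equiv W_p^0,\qquad\eta_p\equiv0\pmod{\Delta^b},\label{eq.near}\\
z\equiv\psi_p(W_p,\eta_p/\lambda_p)\pmod{\Delta^nA_p'}.\label{eq.match}
\end{gather}
Here $\psi_p$ is the function \eqref{eq.psi} of the family $(C_p,\zeta_p)$. If $\sX_i$ is the chart of this family, both sides of \eqref{eq.match} are points of $\sX_i(A_p')\subset (A_p')^N$. Indeed, by \eqref{eq.near}, the point $z$ lies in this chart modulo $\Delta$, and the denominator of $\psi_p$ is congruent to $1$ modulo $\Delta$.

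Put $n_0=m-c=\ell+b+c$. There is a solution of level $n_0$. To see this, apply Lemma~\ref{lem.hensel} to $\sX$. It gives points $z\in\sX(A_U)$ and $w_p\in\sX(A_p)$ congruent to $z^0$ modulo $\Delta^{n_0}$. Apply it again to $\Spec C_p$, with $A_p$ regarded as a $B_i$-algebra through $w_p$. It gives $W_p$ with $w(W_p)=w_p$ and $W_p\equiv W_p^0$ modulo $\Delta^{n_0-c}$. Finally take $\eta_p=0$.

\begin{lem}\label{lem.step}
For $n\ge n_0$, every solution of level $n$ is congruent modulo $\Delta^{n-\ell-c}$ to a solution of level $n+1$.
\end{lem}

\begin{proof}
Put $s=n-\ell$. By \eqref{eq.const}, we have
\[
s-c\ge b>2c,\qquad s+b-c=n+1 .
\]
Write $\sigma_p=\eta_p/\lambda_p$ and $w_p=w(W_p)$, and define $\epsilon_p\in(A_p')^N$ by
\[
z-\psi_p(W_p,\sigma_p)=\Delta^n\epsilon_p .
\]
Both terms on the left satisfy the equations of $\sX_i$, and both are congruent to $z^0$ modulo $\Delta^b$. By Taylor's formula, $\epsilon_p$ is a tangent vector at $z^0$ modulo $\Delta^b$. Apply Lemma~\ref{lem.hensel} to $T_i$, with $A_p'$ regarded as a $B_i$-algebra through $z^0$. It shows that $\epsilon_p$ is congruent modulo $\Delta^{b-c}$ to an element of $\sT_p\otimes A_p'$. Hence
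\[
\epsilon_p\equiv e_p\pmod{\Delta^{b-c}}\qquad\text{for some }e_p\in\sT_p[1/\lambda_p].
\]
Let $\xi$, $\xi_p$, $\theta_p$ be as in \eqref{eq.linear}.

The ideal $\Delta^sA_U/\Delta^{s+b}A_U$ has square zero and is isomorphic to $A_U/\Delta^b$. So the lifts of $z\bmod\Delta^s$ to $\sX(A_U/\Delta^{s+b})$ form a torsor under
\[
\Hom\big((z^0)^*\Omega_{\sX/B},A_U/\Delta^b\big).
\]
Thus $z+\Delta^s\xi$ is a well-defined point of $\sX(A_U/\Delta^{s+b})$. In the same way, $w_p+\Delta^s\xi_p$ is a point of $\sX(A_p/\Delta^{s+b})$. By Lemma~\ref{lem.hensel}, there are $z'\in\sX(A_U)$ and $w_p'\in\sX(A_p)$ with
\[
z'\equiv z+\Delta^s\xi,\qquad w_p'\equiv w_p+\Delta^s\xi_p\pmod{\Delta^{n+1}}.
\]
Since $w_p'\equiv w_p$ modulo $\Delta^s$, the same lemma gives $W_p'\colon C_p\to A_p$ with $w(W_p')=w_p'$ and $W_p'\equiv W_p$ modulo $\Delta^{s-c}$. Put
\[
\eta_p'=\eta_p+\Delta^s\theta_p,\qquad \sigma_p'=\eta_p'/\lambda_p .
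\]
The new data are congruent to the old ones modulo $\Delta^{s-c}$. In particular they satisfy \eqref{eq.near}.

We now compare $\psi_p(W_p',\sigma_p')$ with $\psi_p(W_p,\sigma_p)$, term by term in \eqref{eq.psi}. The linear term changes by
\[
(\sigma_p'-\sigma_p)\,v(W_p')+\sigma_p\big(v(W_p')-v(W_p)\big)
\equiv\Delta^s\theta_p\,\frac{v(W_p^0)}{\lambda_p}\pmod{\Delta^{s+b-c}}.
\]
The term $\sigma^2r$ is unchanged modulo $\Delta^{s+b-c}$. Indeed, $\sigma_p'^2-\sigma_p^2$ is divisible by $\Delta^{s+b}$, the element $\sigma_p^2$ is divisible by $\Delta^{2b}$, and the value of $r$ is unchanged modulo $\Delta^{s-c}$. Altogether, modulo $\Delta^{n+1}$,
\[
z'-\psi_p(W_p',\sigma_p')\equiv\Delta^n\epsilon_p+\Delta^s\Big(\xi-\xi_p-\theta_p\frac{v(W_p^0)}{\lambda_p}\Big)=\Delta^n(\epsilon_p-e_p)\equiv0 .\qedhere
\]
\end{proof}

\subsection{Algebraization}

Iterating Lemma~\ref{lem.step} and passing to the limit, we obtain $z$, $W_p$ and $\eta_p$ for which \eqref{eq.match} is an equality. Let $d$ bound the degrees in $\sigma$ of the entries of the $\zeta_p$, and put
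\[
Z_p=\lambda_p^d\,\zeta_p(W_p,\eta_p/\lambda_p)\in A_p^{N+1}.
\]
This vector satisfies the homogeneous equations of $X_t$. Its $i$-th entry is a unit in $A_p'$, so $Z_p\ne0$. Over $A_p'$, it generates the same submodule as the line $z^*\sO(-1)\subset A_U^{N+1}$.

Let $S_{(n)}\subset S$ be the one-dimensional scheme defined by $\Delta^n$. The complement of $U$ in $S_{(n)}$ is the finite set $P$, and the punctured spectrum of its local ring at $p$ is $\Spec(A_p'/\Delta^n)$. So there is a unique coherent subsheaf $\sN_n\subset\sO_{S_{(n)}}^{N+1}$ which equals $z^*\sO(-1)$ on $U\cap S_{(n)}$ and whose stalk at each $p\in P$ is generated by $Z_p$. The quotients $\sO_{S_{(n)}}^{N+1}/\sN_n$ are compatible as $n$ varies.

The ring $R$ is $\Delta$-adically complete and $S$ is projective over it. By Grothendieck's existence theorem \cite[5.1.4]{EGA3}, these quotients come from a quotient $\sO_S^{N+1}/\sN$, for a coherent subsheaf $\sN$.

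Fix $p\in P$. The submodules $\sN_p\otimes A_p$ and $A_pZ_p$ of $A_p^{N+1}$ have the same image modulo every power of $\Delta$. They are closed, so they are equal. In particular $\sN_p\neq0$. A nonzero element of $\sN_p\subset K^{N+1}$ is a multiple of $Z_p$ in $A_p^{N+1}$, so it satisfies the homogeneous equations of $X_t$. Hence $X_t(K)\neq\varnothing$, which proves Theorem~\ref{thm.pert}.\qed

\section{Points in cyclic extensions}\label{sec.app}

We use the following known results.

\begin{itemize}
\item[(i)] A smooth projective separably rationally connected variety over the function field of a curve over an algebraically closed field has a rational point \cite{GHS03}, \cite{dJS03}.
\item[(ii)] In a smooth projective family, the locus of separably rationally connected fibres is open \cite[IV.3.11]{Kol96}.
\item[(iii)] The completion $\hat A$ of an excellent local ring $A$ is a filtered colimit of smooth $A$-algebras \cite{Pop86}. If $A$ is moreover henselian, it follows that solutions in $\hat A$ of polynomial equations over $A$ can be approximated to any order by solutions in $A$. In that case $\hat A$ is a domain if $A$ is.
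\item[(iv)] Let $F$ be a field of characteristic zero. Let $Y\to\mathbb A^1_F$ be a dominant projective morphism from a smooth integral variety, with rationally connected generic fibre. Then the fibre over $0$ contains a geometrically integral rationally connected closed $F$-subvariety \cite{HX09}.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm.disc}}

Let $R=O[[y]]$. By (ii), the scheme $X$ extends to a smooth projective scheme with separably rationally connected fibres over $R[1/\Delta]$, for some $\Delta\in R$ not divisible by $\pi$. We multiply $\Delta$ by $y$ and apply Weierstrass preparation. We may then assume that $\Delta\in O[y]$ is a distinguished polynomial of positive degree.

The ring $R$ is the union of its finitely generated $O[y]$-subalgebras. By (ii) again, there are $B$ and $\sX$ as in Section~\ref{sec.pert} and a homomorphism $t\colon B\to R$ such that $X_t$ is the generic fibre of $X$. Let $m$ be the integer of Theorem~\ref{thm.pert}.

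Let $R^h\subset R$ be the henselization of $O[y]$ at $(\pi,y)$. It is excellent with completion $R$. By (iii), $t$ factors through a smooth $R^h$-algebra $B'$. The ring $O[y]/\Delta^m$ is local and finite over $O$, so
\[
R^h/\Delta^m=O[y]/\Delta^m=R/\Delta^m .
\]
As $B'$ is smooth and $R^h$ is henselian, the map $B'\to R^h/\Delta^m$ lifts to $R^h$. We obtain $t'\colon B\to R^h$ with $t'\equiv t$ modulo $\Delta^m$.

Let $E=\Frac O$. The variety $X_{t'}$ is defined over a finite extension $F\subset\Frac R^h$ of $E(y)$. The union of the fields $\Frac(O'[[y]])$, over all finite extensions $O'\subset\bar O$ of $O$, contains $F$ and an algebraic closure $\bar E$ of $E$. The compositum $F\bar E$ is the function field of a curve over $\bar E$. By (i), $X_{t'}$ has a point over $F\bar E$, hence over some $\Frac(O'[[y]])$. Theorem~\ref{thm.pert} now applies.\qed

\subsection{Proof of Corollary~\ref{cor.solv}}\label{ss.coord}

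Let $Y$ be a smooth projective separably rationally connected variety over $k((u,y))$. By (ii), it extends to a smooth projective scheme with separably rationally connected fibres over $k[[u,y]][1/\Delta]$, for some $\Delta\ne0$. The elements $u+y^j$, $j\ge1$, are pairwise nonassociate primes. So for all but finitely many $j$, the element $x=u+y^j$ does not divide $\Delta$.

We have $k[[u,y]]=k[[x]][[y]]$, and Theorem~\ref{thm.disc} applies with $O=k[[x]]$. It gives a point of $Y$ over the field $k((u,y))\otimes_{k((x))}E'$, for a finite extension $E'$ of $k((x))$. We may take $E'$ normal. Its automorphism group is then solvable, since $k$ is algebraically closed.\qed

\smallskip
If $k$ has characteristic zero, then $E'=k((x^{1/e}))$ for some $e$.

\subsection{Proof of Theorem~\ref{thm.main}}

1) Let $X$ be the given variety. By (iii), the completion $\hat R$ is a domain. Let $\hat K$ be its fraction field. Choose a system of parameters $u,y$ of $R$ and a coefficient field $k\subset\hat R$. Then $\hat R$ is finite over $k[[u,y]]$.

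The Weil restriction $Y$ of $X_{\hat K}$ to $k((u,y))$ is smooth, projective and rationally connected, since geometrically it is a product of conjugates of $X_{\hat K}$. Apply Section~\ref{ss.coord} to $Y$. We find $x=u+y^j\in R$ and $e\ge1$ such that $X$ has a point with values in $\hat K[Z]/(Z^e-x)$.

Let $R_1=R[x^{1/e}]\subset K(x^{1/e})$. It is a domain finite over $R$, so it is local, henselian and excellent. Its completion $\hat R_1=\hat R\otimes_RR_1$ is a domain containing $\hat R$ and $x^{1/e}$. Hence homogeneous equations of $X$ with coefficients in $R$ have a nonzero solution in $\hat R_1$. By (iii), they have a nonzero solution in $R_1$. Finally, $K(x^{1/e})/K$ is cyclic, because $R$ contains all roots of unity by Hensel's lemma.

\smallskip
2) The variety comes from a variety $X$ over a finite extension $L\subset K^\ab$ of $K$. By 1), the Weil restriction of $X$ to $K$ has a point over a cyclic extension $K'\subset K^\ab$. So $X$ has a point with values in $L\otimes_KK'$, hence in $LK'\subset K^\ab$.

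\smallskip
3) Let $f_1,\dots,f_r$ be forms of degrees $d_1,\dots,d_r$ in $N+1$ variables over $K^\ab$, with $\sum d_j\le N$. Choose forms $g_j$ of the same degrees which define a smooth complete intersection. Consider the family
\[
(1-\tau)f_j+\tau g_j=0\qquad(1\le j\le r)
\]
over the affine line with coordinate $\tau$. Its generic fibre is a point or a smooth Fano variety, so it is rationally connected \cite[V.2.13]{Kol96}.

Apply (iv) to a resolution of the closure of the generic fibre, and resolve the subvariety so obtained. This gives a smooth projective rationally connected variety over $K^\ab$ with a morphism to $\{f_1=\dots=f_r=0\}$. It has a rational point by 2).\qed

\begin{rmk}
Countably many radicals suffice. For any system of parameters $u,y$ of $R$, the same proof gives 2) and 3) for the subfield of $K^\ab$ generated over $K$ by the elements $(u+y^j)^{1/e}$, with $j,e\ge1$.
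\end{rmk}

\section{Open problems}

The hypothesis of good reduction along $\pi=0$ in Theorem~\ref{thm.disc} serves only to construct the approximation $t'$. It plays no role in Theorem~\ref{thm.pert}. If it could be removed, the compositum of $\Frac(\mathbb Z_p[[y]])$ with $\overline{\mathbb Q}_p$ would be a natural candidate for the $C_1$ property. In equal characteristic we avoided the issue by changing coordinates, which is not possible in mixed characteristic.

In positive characteristic, Corollary~\ref{cor.solv} yields a solvable rather than an abelian extension, and it concerns only smooth separably rationally connected varieties. We do not know whether $\overline{\mathbb F}_p((x,y))^\ab$ is $C_1$.

Our argument is confined to dimension two, where the divisors carrying the attached curves can be chosen disjoint. It says nothing about $\C((x_1,\dots,x_n))^\ab$ for $n\ge3$, about the global field $\C(x,y)^\ab$, or about Artin's original conjecture.

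\end{document}
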